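\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vm}{\bm{m}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\tom}{\widetilde\omega}
\newcommand{\D}{\,{\rm d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ls}{\lesssim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}

\title{\bf Non--uniqueness of smooth solutions of the Euler system of gas dynamics}
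\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Euler system of an ideal gas is ill posed in the class of $C^\infty$ solutions if a vacuum region is present. The result holds in one space dimension and for every adiabatic exponent.
\begin{itemize}
\item One initial state gives rise to infinitely many solutions whose density, momentum, energy, entropy and fluxes are $C^\infty$ in space and time. They have bounded velocity and temperature and produce no entropy.
\item Each of them is a $C^\infty$ limit of smooth solutions without vacuum.
\item Consequently, no selection of weak or dissipative measure--valued solutions depends continuously on the data, not even from $C^\infty$ to distributions.
\end{itemize}
The solutions separate through parametric resonance of sound waves trapped in a layered atmosphere. Convex integration is not used.
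\end{abstract}

{\small
\noindent{\bf 2020 Mathematics Subject Classification:} 35 Q 31, 35 A 02, 35 R 25

\medbreak
\noindent{\bf Keywords:} Euler system of gas dynamics, classical solutions, non--uniqueness, vacuum, selection criteria

\tableofcontents
}

\section{Introduction}

The density $\vr$, momentum $\vm=\vr\bm u$ and energy $E$ of an inviscid gas in a container $\Omega\subset R^d$, $d=1,2,3$, satisfy
\begin{equation}\label{euler}
\partial_t\vr+\Div\vm=0,\quad
\partial_t\vm+\Div\Big(\frac{\vm\otimes\vm}{\vr}\Big)+\nabla_xp=0,\quad
\partial_tE+\Div\Big[(E+p)\frac{\vm}{\vr}\Big]=0,
\end{equation}
with $\vm\cdot\bm n|_{\partial\Omega}=0$. For an ideal gas with temperature $\vt$ and total entropy $S$,
\[
p=\vr\vt,\qquad E=\frac12\vr|\bm u|^2+\frac{p}{\gamma-1},\qquad S=\frac{\vr}{\gamma-1}\log\frac{p}{\vr^\gamma},\qquad\gamma>1.
\]
The entropy inequality $\partial_tS+\Div(S\bm u)\ge0$ does not make weak solutions unique:
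\begin{itemize}
\item In several dimensions, convex integration produces infinitely many admissible solutions \cite{DS,FKKM}. For the isentropic system this also happens with smooth data, after a discontinuity has formed \cite{CKMS}.
\item In one dimension, see \cite{CVY} for continuous weak solutions of certain hyperbolic systems, and \cite{Kr,psys} for entropy solutions of the $p$--system.
\end{itemize}
These solutions are irregular. This leaves the hope that a further admissibility or selection criterion restores well--posedness. Building on \cite{BFH}, Feireisl and Luk\'a\v cov\'a-Medvi\v dov\'a \cite{FL} select one dissipative measure--valued (DMV) solution for each state in the class
\begin{equation}\label{XD}
\vr_0\ge0,\qquad\int_\Omega E_0\D x<\infty,\qquad S_0\ge\underline s\vr_0 .
\end{equation}
Their selection is Borel measurable, and hence continuous outside a set of small measure. We show that on this class regularity does not imply uniqueness, and that no criterion yields continuous dependence.

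\subsection{Main results}

\begin{Definition}[{\bf Smooth solution}]
We call $U=(\vr,\vm,S)$ a \emph{smooth solution} on a time interval $I$ if the functions $\vr$, $\vm$, $E$, $S$, $p$, $\vm\otimes\bm u$, $(E+p)\bm u$, $S\bm u$, set to zero where $\vr=0$, belong to $C^\infty(I\times\overline\Omega)$ and satisfy \eqref{euler}, the boundary condition, and $\partial_tS+\Div(S\bm u)=0$ pointwise. Convergence in $C^\infty$ refers to all these functions.
\end{Definition}

\begin{Theorem}[{\bf Non--uniqueness of smooth solutions}]\label{T1}
Let $\gamma>1$ and $d\in\{1,2,3\}$. There are a box $\Omega$, a time $T>0$, and smooth solutions $U^k$, $k=1,2,\dots$, on $[-T,T]$, depending only on $(t,x_1)$, such that
\[
U^k(t)=U^l(t)\ \text{ for } t\le0,\qquad U^k(t)\ne U^l(t)\ \text{ for all } 0<t\le T,\ k\ne l.
\]
Moreover:
\begin{itemize}
\item The velocity and the temperature are bounded, and $S^k\ge\underline s\vr^k$ for a constant $\underline s$.
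\item The gas occupies the region $x_1>X^k(t)$, where $X^k\in W^{2,\infty}(-T,T)$.
\item At time $-T$, the velocity is $C^\infty$ and the temperature is Lipschitz up to the vacuum.
\end{itemize}
\end{Theorem}

\begin{Theorem}[{\bf Approximation without vacuum}]\label{T2}
Each $U^k$ is the limit in $C^\infty([0,T]\times\overline\Omega)$ of smooth solutions satisfying $\vr>0$, $\vt>0$ and $S\ge\underline s\vr$ on $[0,T]\times\overline\Omega$.
\end{Theorem}

By weak--strong uniqueness, a DMV solution obeying the minimum entropy principle coincides with a Lipschitz solution with the same data, provided the density and temperature of the latter are bounded away from zero, see \cite{BF} and \cite[Theorem 6.2]{FLMS}. Interlacing the approximations of $U^1$ and $U^2$ gives the following conclusion.

\begin{Corollary}[{\bf No continuous selection}]\label{C1}
There is a sequence of smooth data with positive density and temperature, belonging to \eqref{XD} and converging in $C^\infty(\overline\Omega)$, along which no selection of admissible weak or DMV solutions converges in $\mathcal D'((0,T)\times\Omega)$.
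\end{Corollary}

Vacuum is necessary in Theorem \ref{T1}. Uniqueness with vacuum is known under additional assumptions that include control of the velocity gradient, see \cite{GJW,IT,LL,MUK}. In our example this gradient is unbounded near the vacuum as $t\to0+$, although the conservative variables are smooth. The specific entropy $S/\vr$ tends to $+\infty$ at the vacuum, as \eqref{XD} permits.

\subsection{Strategy of the proof}

We start from an atmosphere that accelerates uniformly into vacuum. Its density vanishes to infinite order at the edge, which sound nevertheless reaches in finite time. The atmosphere contains infinitely many warm layers, and the $j$th one traps an acoustic mode $e_j$ of frequency close to $r^j$, $r>1$.

\begin{itemize}
\item {\bf Background flow.} A smooth sound wave arrives at the edge at $t=0$ and shakes it at the sum of the frequencies of $e_{j+1}$ and $e_j$ during an interval $I_j$. These intervals accumulate at $0+$, see Section \ref{S4}.
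\item {\bf Amplification.} During $I_j$, a perturbation in the mode $e_{j+1}$ is amplified and passed to $e_j$. It can therefore emerge from $j=\infty$ with zero data, see Section \ref{S5}.
\item {\bf Regularity.} The perturbation does not cascade back to high frequencies, see Section \ref{S6}.
\end{itemize}

Passing a solution through infinitely many frequencies by means of oscillating coefficients is a classical source of linear counterexamples, see Colombini, Jannelli and Spagnolo \cite{CJS}. Here the coefficients must themselves solve the unforced Euler system. Evolving gas dynamics in the material variable through a layered entropy profile is an idea of Temple and Young \cite{TY}. Non--uniqueness caused by instability at vanishing scales appears, for incompressible fluids, in the work of Jia and \v Sver\'ak \cite{JS} and Vishik \cite{V}.

\section{A layered atmosphere}\label{S2}

It is enough to treat $d=1$. Label a particle by $s\le0$ if the mass to its left is $e^s$, and write $p=e^sq$, $F(q)=-\gamma q^{-1/\gamma}$. Given a profile $w(s)>0$, the Euler system reads
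\begin{equation}\label{lag}
u_t=-(q+q_s),\quad u_s=-wF(q)_t,\qquad\text{so that}\qquad q_{ss}+q_s=wF(q)_{tt}.
\end{equation}
The Eulerian quantities are recovered from
\begin{equation}\label{eul}
x_t=u,\quad x_s=\gamma wq^{-1/\gamma},\quad\vr=\frac{e^sq^{1/\gamma}}{\gamma w},\quad\vt=\gamma wq^{1-1/\gamma},\quad\frac p{\vr^\gamma}=e^{(1-\gamma)s}(\gamma w)^\gamma .
\end{equation}
The state $q=1$, $u=-t$ is a solution for every $w$.

\subsection{A single layer}

Let $W\ge\eta$ be equal to the constant $\eta$ outside a compact set. For $\eta\om^2<1/4$ put $\delta(\om)=\frac12-(\frac14-\eta\om^2)^{1/2}$. Let $q_\om$ be the solution of $q''+q'+\om^2Wq=0$ equal to $e^{-\delta s}$ near $-\infty$. Near $+\infty$,
\[
q_\om=\tau(\om)e^{-\delta s}+\widetilde\tau(\om)e^{-(1-\delta)s}.
\]
The function $\tau$ is analytic and $\tau(0)=1$. We call its finitely many zeros $\nu>0$ with $\eta\nu^2\le1/5$ \emph{trapped frequencies}.

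\begin{Lemma}\label{L0}
There are $\mu\in(1,2)$, $r_0>1$ and $C$ such that, for arbitrarily small $\eta>0$, a smooth $W$ as above can be found with $W'\le\mu W$, $\sup W+\int(W-\eta)\le C$, $\tau(1)=0$, and
\begin{equation}\label{model}
\int_RWe^s\,q_1\,q_{1/r}\,q_{1+1/r}\D s>0\qquad\text{for } 1<r\le r_0 .
\end{equation}
\end{Lemma}

\begin{proof}
Consider first $\eta=0$ and $W_0=e^{2s}\bm 1_{s<\log(\pi/2)}$, with $q_\om(-\infty)=1$. On the support of $W_0$ we have $q_\om=\sin(\om\xi)/(\om\xi)$, $\xi=e^s$, and $\tau(\om)=\cos(\pi\om/2)$. For $r=1$ the integral in \eqref{model} equals $\int_0^{\pi/2}\sin^2\xi\,\frac{\sin2\xi}{2\xi}\D\xi>0$.

By the Volterra equation, $e^{\delta s}q_\om$, $\tau$ and $\widetilde\tau$ depend continuously on $\om$, $\eta$ and $W-\eta\in L^1$, as long as $W=\eta$ for $s\ge1$. Positivity of the integral and the sign change of $\tau$ near $1$ thus persist for $W_1=e^{\mu s}\chi(s)$, with $\mu<2$ and a smooth non--increasing cut--off $\chi$, if $W_1$ is close to $W_0$ in $L^1$.

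Next take $W=\eta\,\Phi(W_1/\eta)$, where $\Phi$ is smooth and convex, $\Phi=1$ on $[0,\frac12]$, and $\Phi(z)=z$ for $z\ge2$. Since $0\le z\Phi'\le\Phi$, we have $W'\le\mu W$. Also $W-\eta\to W_1$ in $L^1$ as $\eta\to0$. Multiplying $W$ by a constant, we move the zero of $\tau$ to $1$. Finally, $\delta(1+1/r)-\delta(1)\ge\eta$, so the region $s\ge1$ contributes $O(|\tau(1/r)|+\eta)$ to \eqref{model}. This is small for $\eta$ small and $r$ close to $1$.
\end{proof}

\subsection{The profile}

Fix a large integer $n_1$, depending on $\mu$ and $r_0$. Then fix $\eta$ small depending on $n_1$, and $W$ from Lemma \ref{L0}. Choose $r\in(e^{1/(2n_1)},e^{1/n_1})$ transcendental over the field generated by the trapped frequencies. Let $n_2$ be the largest integer with $36\eta r^{2n_2}\le3/16$. As $\eta$ is small, $n_2\ge4n_1$.

Consider the numbers $\nu r^i$, with $\nu$ trapped and $|i|\le n_2+1$. By transcendence, there is a small $\delta_0>0$ such that:
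\begin{itemize}
\item[(N)] These numbers are more than $10\delta_0$ apart from each other and from $1+r$. The sum or difference of two of them is more than $10\delta_0$ away from $1+r$, except for the sum of $1$ and $r$.
\end{itemize}

Fix a large $P_0$, and let $(P_j)$ be any sequence with
\begin{equation}\label{Pj}
0\le P_{j+1}-P_j\le\frac1{j+1},\qquad P_j\to\infty .
\end{equation}
It will be specified in Section \ref{S6}. Put
\[
\om_j=r^j,\qquad K_j=e^{P_j},\qquad s_0=0,\qquad s_{j+1}=s_j-2P_j .
\]
\emph{Block} $j$ is the interval $[s_j-P_j,s_j+P_{j-1}]$, and block $0$ ends at $0$. On block $j$ set $w=\om_j^{-2}W(s-s_j)$, except on its first unit interval, where $\om_j^2w$ rises from $\eta r^{-2}$ to $\eta$ by a fixed smooth step. Then
\begin{equation}\label{wmu}
w'\le\mu w,\qquad|w^{(n)}|\le C_nw,\qquad e^{cs}w^{-n}\to0\ \text{ as } s\to-\infty\ \text{ for all } c,n>0 .
\end{equation}
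We also use the travel time $y=\int_{-\infty}^s\sqrt w$ as a coordinate. On block $j$,
\[
w\asymp\om_j^{-2},\qquad y\asymp P_j\om_j^{-1},\qquad\int_{-\infty}^sw\asymp P_j\om_j^{-2}.
\]

The last parameter is an integer $j_0$, large depending on $P_0$. Constants in $\ls$, $\asymp$ and $O(\cdot)$ depend only on $\gamma,W,r$. The symbol $o(1)$ denotes a quantity that is uniformly small when $P_0$ and $j_0$ are large. The constants $C,C_n$ may also depend on $P_0$ and $j_0$. \emph{Unless stated otherwise, they do not depend on the sequence $(P_j)$.}

\section{Trapped modes}\label{S3}

Let $\|\cdot\|$ and $\ip\cdot\cdot$ refer to the measure $we^s\D s=z\D y$, $z=e^s\sqrt w$. On $(s_N,0)$ consider
\[
L=-w^{-1}(\partial_s^2+\partial_s)=-\partial_y^2-h\partial_y,\qquad h=z_y/z,\qquad h^2+|h_y|\ls w^{-1},
\]
with the Neumann condition at $s_N$ and the Dirichlet condition at $0$. Put $B=L^{1/2}$, so that $\|Bf\|=\|f_y\|$. Let $f_k$ be real orthonormal eigenfunctions, $Bf_k=\varpi_kf_k$. The Cauchy--Schwarz inequality gives
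\begin{equation}\label{trace}
|f(s)|\le e^{-s/2}\|Bf\|,\qquad\text{whence}\qquad\|f\|\le C\|Bf\|,\qquad\sum_{\varpi_k\le\Lambda}e^sf_k(s)^2\le\Lambda^2 .
\end{equation}

Let $j\ge j_0$ and $N\ge2j$. The \emph{window} $\cW_j$ is the union of the blocks $i$ with $|i-j|\le n_2$. In the proofs of this section we rescale so that $\om_j=1$, and write $P=P_j$, $K=K_j$.

If $Lf=\om^2f$ and $\om\le6$, then $\phi=e^{s/2}f$ solves $\phi''=(\frac14-\om^2w)\phi$. On block $i$ of the window put $\kappa_\om=(\frac14-\om^2\eta r^{2(j-i)})^{1/2}\ge\frac14$. We call this block \emph{resonant} if $|\om-\nu r^{i-j}|<\delta_0$ for a trapped $\nu$. By (N), at most one block is resonant. We repeatedly use the following fact.
\begin{itemize}
\item[(F)] Suppose $\phi\phi'\ge0$ at the left end of a string of non--resonant blocks. Then $|\phi|+|\phi'|$ is comparable to its initial value times $\exp\int\kappa_\om$ along the string, and up to the centre $s_i$ of the next block. The same holds from right to left if $\phi\phi'\le0$ at the right end.
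\end{itemize}
Indeed, a step of $w$ preserves the sign condition by convexity. A flat part makes the decaying exponential negligible compared with the growing one. A layer multiplies the growing one by $\tau(\om r^{j-i})$, which is bounded away from zero if the block is not resonant.

On the blocks $i\ge j+n_2$ we have $\om^2w\le1/8$, so the condition $\frac14\le\phi'/\phi\le\frac12$ is preserved there. It therefore holds for solutions with $f_s=0$ at $s_N$ or at $-\infty$.

\begin{Lemma}\label{L1}
There are $\tom_j=(1+o(1))\om_j$ and real $e_j\in C_c^\infty(\cW_j)$, independent of $N$, such that
\begin{equation}\label{quasi}
\|e_j\|=1,\qquad\|\partial_y^ne_j\|\ls_n\om_j^n,\qquad\|(L-\tom_j^2)e_j\|\le K_j^{-2000}\om_j^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Consider the Dirichlet problem on $\cW_j$. A cut--off of $q_1(\cdot-s_j)$ is an approximate eigenfunction, so there is an eigenfrequency $\tom_j=1+o(1)$. By (N) and (F), every eigenfunction with frequency $\om$ within $3\delta_0$ of $1$ satisfies, after normalisation,
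\begin{equation}\label{loc}
|\phi(s)|+|\phi'(s)|\asymp\exp\Big(-\Big|\int_{s_j}^s\kappa_\om\Big|\Big).
\end{equation}
As $P\to\infty$, such an eigenfunction converges strongly to the trapped state of the single layer, up to sign. Two of them cannot be orthogonal. Hence $\tom_j$ is the only eigenfrequency within $3\delta_0$ of $1$. We obtain $e_j$ by cutting off the eigenfunction near the ends of the window, where \eqref{loc} is $O(K^{-n_2/2})$.
\end{proof}

Put $\Omega_j=\tom_j+\tom_{j+1}$. Let $\beta_j$ solve $\beta''+\beta'+\Omega_j^2w\beta=0$ with $\beta(-\infty)=1$, and let $\Gamma_j=\ip{\beta_je_j}{e_{j+1}}$.

\begin{Lemma}\label{L2}
We have $|\beta_j|\ls\min\{1,(\om_j\sqrt w)^{-4}\}$, $|\partial_y\beta_j|\ls\om_j$, and $K_j^{-2}\le|\Gamma_j|\ls1$.
\end{Lemma}

\begin{proof}
Fix $\theta\in(\mu/2,1)$ and put $H=\theta\beta^2+2\theta\beta\beta'+\beta'^2+\Omega_j^2w\beta^2$. By \eqref{wmu},
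\[
H'=-2(1-\theta)\beta'^2-(2\theta w-w')\Omega_j^2\beta^2\le-c(\mu)\min\{1,\Omega_j^2w\}H .
\]
This gives the first bound. Together with the equation it also gives $|\beta'|\ls\min\{1,w\}$, which implies the second.

On the blocks $i\le j-n_2+3n_1$, the quantity $\Omega_j^2w$ exceeds an absolute constant. Consequently, with $c_0>0$ depending only on $\mu$,
\begin{equation}\label{btail}
\int|\beta|w\D s\ls P,\qquad\int_{\text{blocks } i\le j-n_2+n_1}|\beta|w\D s\ls K^{-c_0n_1}.
\end{equation}

For the lower bound, write $\Gamma_j=\int\beta\phi_j\phi_{j+1}w\D s$ with $\phi_i=e^{s/2}e_i$. We measure the three factors, together with their derivatives, at $s_{j+1}$. By \eqref{loc}, the sizes of $\phi_{j+1}$ and $\phi_j$ are $\asymp1$ and $\gtrsim K^{-1}$.

To the left of the window, $\xi=\beta'/\beta$ lies in $[-\frac12,0]$ and $\xi'\ge-\xi/2-\Omega_j^2w$, so $\int|\xi|\le2\Omega_j^2\int w$. In the window, no block is resonant for $\Omega_j$ and (F) applies. Thus the size of $\beta$ is
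\[
\gtrsim\exp\Big(-2\Omega_j^2\int_{-\infty}^{s_{j+1}}w\Big)\gtrsim K^{-1/2},
\]
because $\eta n_1$ is small.

Divide each factor by its size. For $s\le s_{j+1}$ the product is then $O(e^{-|s-s_{j+1}|/4})$. For $s\ge s_{j+1}$, (F) and \eqref{loc} bound it by a multiple of
\[
\exp\Big(-\int_{s_{j+1}}^s\big[(\kappa_{\tom_{j+1}}-\kappa_{\Omega_j})+(\tfrac12-\kappa_{\tom_j})\big]\Big),
\]
which decays exponentially, uniformly in $P$. By dominated convergence, the modulus of the normalised integral tends to a positive multiple of \eqref{model} as $P\to\infty$. Hence $|\Gamma_j|\gtrsim K^{-3/2}$.
\end{proof}

Let $\Pi$ be the spectral projection on $\{\varpi_k\le K_j^{100}\om_j\}$, and put $V=\Pi B^{1/2}\beta_jB^{1/2}\Pi$. In the basis $(f_k)$, let $V^\pm$ be obtained from $V$ by keeping only the entries with $|\varpi_k\pm\varpi_l-\Omega_j|<\delta_0\om_j$.

\begin{Lemma}\label{L3}
The Hilbert--Schmidt norm of $V$ is at most $K_j^{301}\om_j$. For $i=j,j+1$,
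\[
\big\|V^+-(\tom_j\tom_{j+1})^{1/2}\Gamma_j(e_j\otimes e_{j+1}+e_{j+1}\otimes e_j)\big\|+\|V^-e_i\|+\|(V^-)^*e_i\|\ls K_j^{-3}\om_j .
\]
\end{Lemma}

\begin{proof}
We have $|\ip{\beta f_k}{f_l}|\le\||\beta|^{1/2}f_k\|\,\||\beta|^{1/2}f_l\|$, and \eqref{trace}, \eqref{btail} give
\begin{equation}\label{HS}
\sum_{\varpi_k\le\Lambda}\||\beta|^{1/2}f_k\|^2\ls P\Lambda^2 .
\end{equation}
This proves the first claim.

Let $\varpi_k\le6$. Put $g_k=f_k$ if no block is resonant, and $g_k=f_k-\ip{f_k}{e_i}e_i$ if $|\varpi_k-\om_i|<\delta_0$ with $i\in\{j,j+1\}$. We claim that, summing over these $k$ and decreasing $c_0$,
\begin{equation}\label{gk}
\sum_k\||\beta|^{1/2}g_k\|^2\ls K^{-c_0n_1}\le K^{-100}.
\end{equation}
By \eqref{trace} and \eqref{btail}, only the region to the left of block $j-n_2+n_1$ needs attention. Let $m_k$ be the norm of $f_k$ on $\cW_j\cup\cW_{j+1}$. By \eqref{trace}, $\sum m_k^2\ls P$.

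In the non--resonant case, (F) bounds the norm of $f_k$ on that region by $K^{-c_0n_1}m_k$. In the other case, to the right of block $i$, the function $e^{s/2}f_k$ is a sum of an increasing and a decreasing solution as in (F). It is therefore $O(K^{-c_0n_1}m_k)$ on block $j-n_2+n_1$. The same is true at the left end of $\cW_i$, with exponential decay beyond it. Cutting off at these two places gives an approximate Dirichlet eigenfunction on $\cW_i$. By the spectral gap found in Lemma \ref{L1}, it equals $\ip{f_k}{e_i}e_i+O(K^{-c_0n_1}m_k)$. This proves \eqref{gk}.

By (N), an entry of $V^+$ has either a non--resonant index, or two frequencies within $\delta_0$ of $1$ and $r$. The former entries are negligible by \eqref{HS} and \eqref{gk}. The latter give the stated rank two operator, because \eqref{quasi} concentrates the spectral measure of $e_i$ at $\tom_i$.

In $V^-e_i$ and $(V^-)^*e_i$, we may discard the frequencies of $e_i$ farther than $\delta_0$ from $\om_i$, again by \eqref{quasi}. Then $(V^-)^*e_i$ vanishes, and by (N) only non--resonant indices with $\varpi_k\le6$ occur in $V^-e_i$.
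\end{proof}

\section{Step 1 -- the background flow}\label{S4}

For $j\ge j_0$ define
\[
t_j=\om_j^{-1/4},\quad I_j=[t_{j+1},t_j],\quad a_j=K_j^{-1000},\quad\lambda_j=\frac{\gamma+1}{4\gamma}\,a_j|\Gamma_j|(\tom_j\tom_{j+1})^{1/2},
\]
and put $T_0=t_{j_0}$. We regard $P,K,a,\om,\lambda$ as step functions of $t\in(0,T_0]$. By \eqref{Pj}, $K_j\le Cj$. For $j_0$ large we therefore have
\begin{equation}\label{scales}
\om\asymp t^{-4},\qquad t\le a^2,\qquad t^{-3}\le\lambda,\qquad aK^{-2}\om\ls\lambda\ls a\om .
\end{equation}
Choose $\chi_j\in C_c^\infty(I_j;[0,1])$ with $|\chi_j^{(n)}|\ls_n\lambda_j^n$, equal to $1$ except within $1/\lambda_j$ of the end points. We look for $q=1+Q_t$, $u=-(t+Q+Q_s)$, where
\begin{equation}\label{Q}
Q_{ss}+Q_s=wF(1+Q_t)_t,\qquad Q(t,-\infty)=\sum_{j\ge j_0}\frac{a_j}{\Omega_j}\chi_j(t)\sin\Omega_jt .
\end{equation}
Then \eqref{lag} holds. We write
\[
\bar t=\min\{\max\{t,0\},T_0\},\qquad\hat t=\min\{\bar t+y,T_0\},\qquad\ell=(\overline w+\bar t^{\,8})^{1/2},
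\]
where $\overline w\asymp w$ is the log--linear interpolation of the values $\overline w(s_j)=\om_j^{-2}$. Note that $\hat t^{\,4}\ls\ell$ and $y\ls P(\hat t)\ell$.

\begin{Proposition}[{\bf Background flow}]\label{P1}
Problem \eqref{Q} has a smooth solution on $R\times(-\infty,0]$, vanishing for $t\le-2y$, with the following properties.
\begin{itemize}
\item[(i)] $|\partial_t^kQ|\ls(a\sqrt P)(\hat t)\,\hat t^{\,4}\ell^{-k}$ for $k\le5$, and $|\partial_t^kQ_s|\ls(a\sqrt P)(\hat t)\,\hat t^{\,4}w\ell^{-k-2}$ for $k\le3$.
\item[(ii)] For $t\in I_j$ and $y\le2t$, we have $|q-1-a_j\chi_j\beta_j\cos\Omega_jt|\ls a_j^{21/20}$.
\item[(iii)] Let $t=t_*(y)$ be the forward characteristic issuing from $t=y=0$, and put $v=t-t_*(y)$. Then $|\partial_t^nq|\le C_nv^{-C_n}$ for $v>0$, $t\le T_0$.
\item[(iv)] Each derivative of $Q$ is bounded by a multiple of a power of $1/w$. Here the constants may depend on $(P_j)$.
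\end{itemize}
\end{Proposition}

The characteristics have slopes $\D t/\D y=\pm F'(q)^{1/2}$, close to $\pm1$. By (i),
\begin{equation}\label{far}
|q_t|+|q_{tt}|\ls1\qquad\text{if } t\le4y,\ y\le2T_0 .
\end{equation}
In particular, $t_*$ is well defined.

\begin{proof}
We treat $s$ as the evolution variable. Let $Q^{J,N}$, $N\ge J$, be the solution starting at $s_N$ with $Q_s=0$ and with $Q$ equal to the sum in \eqref{Q} over $j\le J$. For this solution, replace $\max\{t,0\}$ by $\max\{t,t_J\}$ in $\bar t$. We derive uniform estimates and obtain $Q$ as a limit along a subsequence.

\medskip\noindent\emph{Energy inequality.}
The function $f=\partial_t^nQ$ solves $f_{ss}+f_s=w(bf_t+\cR_n)_t$. For $n\ge1$, $b=F'(q)$ and $\cR_n=\partial_t^nF(q)-b\,\partial_t^nq$. For $n=0$, $b=(F(q)-F(1))/(q-1)$ and $\cR_0=0$. Put
\[
\cE_n=\frac12\int(\theta f^2+2\theta ff_s+f_s^2+wbf_t^2)\D t,\qquad\cD_n=\int(f_s^2+wf_t^2)\D t .
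\]
Multiply the equation by $\theta f+f_s$ and use $w'\le\mu w$. As long as $\frac12\le q\le2$,
\begin{equation}\label{side0}
\cE_n'\le-2c\,\cD_n+\int w\big(|b_s|f_t^2+|\cR_nf_t|+|f_s\partial_t\cR_n|\big)\D t,
\end{equation}
with $c>0$ independent of $n$. Moser's inequalities bound the $L^2_t$ norms of $\cR_n$ and $\partial_t\cR_n$ by $C_n\sup|q_t|$ times those of $f$ and $f_t$, respectively. Hence
\begin{equation}\label{side}
\cE_n'\le-c\,\cD_n+C_n\fn^2\cE_n,\qquad\fn(s)=\sup_t\big(|q_s|+\sqrt w|q_t|\big).
\end{equation}

\medskip\noindent\emph{Proof of (i).}
Assume that, up to some $s^0$, the quantities $|q_s|$ and $\ell^k|\partial_t^k(q-1)|$, $k\le4$, are below a small fixed constant. Fix $t^0$ and put $R=(y+\ell)(t^0,s^0)$. Repeat the derivation of \eqref{side0} with the weight $e^{-|t-t^0|/R}\ell^{2n}$ and sum over $n\le6$. Denote the sums by $\cE$ and $\cD$.

Each product in $\cR_n$ or $\partial_t\cR_n$ has at most one factor $\partial_t^kq$ with $k>4$. The integral in \eqref{side0} is therefore absorbed by $\cD$. So are the terms with a derivative of $\ell$: we have $|\ell_t|\le4T_0^3$ and $\partial_s\ell^2\ls w/P_0$, while $w\ell^{2n-2}|\partial_t^nQ|^2$ is part of the dissipation of order $n-1$. The exponential weight contributes $O(\sqrt wR^{-1}(\cD\cE)^{1/2})$.

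Thus $\cE'\ls wR^{-2}\cE$. Since $\int^{s^0}w\ls R^2$, we get
\[
\cE(s^0)\ls\cE(s_N)\ls R\,\big(a(\hat t)\hat t^{\,4}\big)^2,
\]
with $\hat t$ evaluated at $(t^0,s^0)$. Apply the Sobolev inequality on an interval of length $\ell$ and use $R\ls P(\hat t)\ell$. This gives the first bound in (i). The second follows from $Q_s=\int^se^{s'-s}wF(q)_t\D s'$. As $a\sqrt P=o(1)$, these bounds improve the assumption, and the solution exists up to $s=0$.

\medskip\noindent\emph{Proof of (ii).}
Rescale to $\om_j=1$. If $\sqrt w\ge a^{-1/10}$, both $q-1$ and $a\beta_j$ are $O(a^{11/10}\sqrt P)$. Otherwise put $Z=Q-\sum_ia_i\Omega_i^{-1}\chi_i\beta_i\sin\Omega_it$. It has zero data at $s=-\infty$, and by (i) and \eqref{scales},
\[
Z_{ss}+Z_s-wZ_{tt}=O(wa^2P)
\]
on the domain of dependence of a unit interval around $t$. This domain has width $O(Pa^{-1/10})$, and $\int^sw\ls Pa^{-1/5}$. Cut off the right--hand side outside the domain and apply the energy inequality with $b=1$. We get $\|Z\|_{L^2}\ls a^{17/10}$ on the unit interval. Interpolation with $|Z_{ttt}|\ls a\sqrt P$ gives $|Z_t|\ls a^{7/5}\sqrt P$, which proves (ii).

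\medskip\noindent\emph{Proof of (iii).}
For $Q^{J,N}$, (i) gives $\fn\ls\max_{j\le J}a_j\sqrt{P_j}\min\{1,\om_j/\om_i\}$ on block $i$. Thus $\int\fn^2\D s\ls J$, and \eqref{side} yields $|\partial_t^nQ^{J,N}|\le C_nt_J^{-C_n}$.

For $J'>J$, the solutions $Q^{J',N}$ and $Q^{J,N}$ agree to the future of the forward characteristic from $(t_{J+1},s_N)$. For $y\ge t_J$ this curve lies in the region \eqref{far}. By Gronwall's lemma, in the limit it stays in $v\ls t_J$. Choosing $t_J$ to be a small multiple of $v$ proves (iii).

\medskip\noindent\emph{Proof of (iv).}
Since $a_j\sqrt{P_j}\to0$, we have $\fn(s)\to0$ as $s\to-\infty$, uniformly in $J,N$. Next, $\cE_0$ is non--increasing by \eqref{side0}, and $\cE_n\ls\cD_n+w^{-n}\cE_0$ by Plancherel's theorem. For $s$ sufficiently negative, \eqref{side} thus gives $\cE_n'\le-c'\cE_n+C_nw^{-n}$. As $(\log\overline w)'\to0$, it follows that $w^n\cE_n$ is bounded. Derivatives in $s$ are obtained from the equation.
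\end{proof}

\section{Step 2 -- amplification}\label{S5}

The function $q+\psi$ solves the last equation in \eqref{lag} if and only if
\begin{equation}\label{pert}
G_{tt}+L\psi=0,\qquad G=F(q+\psi)-F(q).
\end{equation}
Let $J$ be large and $N=3J$. We solve \eqref{pert} on $(s_N,0)$, with the boundary conditions of Section \ref{S3} and the data
\[
G=\sigma Le_{J+1},\quad G_t=0\qquad\text{at } t=t_{J+1}.
\]
This is a non--degenerate quasilinear wave equation with compatible smooth data. Define
\[
\alpha=B^{-1/2}G+iB^{-3/2}G_t,\qquad\nabla=(\partial_t,\partial_y).
\]
Given $\ep\in(0,1)$, we call $\sigma\ge0$ \emph{admissible} if a smooth solution exists up to $T_0$ and
\begin{equation}\label{adm}
|\psi|+|\nabla\psi|+|\nabla^2\psi|\le t,\qquad\|\alpha(T_0)\|\le\ep .
\end{equation}
We derive estimates for admissible $\sigma$, uniformly in $J$. By finite speed of propagation, $\psi$ is supported in $\{v\ge0\}\subset\{y\le2t\}$. From now on $b=F'(q+\psi)$. In this region, Proposition \ref{P1}(i) and \eqref{lag} give
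\begin{equation}\label{bb}
|\nabla^k(q-1)|+|\nabla^k(b-1)|\ls aP\om^k\quad(k\le2),\qquad|b_y|\ls aP\om\min\{\om\sqrt w,(\om\sqrt w)^{-2}\}+1 .
\end{equation}

\subsection{A modified energy}

The usual energy estimate allows growth at the rate $a\om$, which is much larger than $\lambda$. The next lemma removes this loss, at the cost of lower order terms.

\begin{Lemma}\label{L4}
Let $bf_{tt}+kb_tf_t+Lf=\cR$, $k\ge2$, where $f_y=0$ at $s_N$ and $f$ is supported in $y\le2t$. Let $\Theta\ge0$ be smooth and vanish near $s_N$. Put $c=b^{-1/2}$, $f_\pm=\sqrt bf_t\mp f_y$, $A_\pm=b^{k-1/2}e^{\mp\Theta}$, and
\[
\cE=\sum_\pm\ip{A_\pm f_\pm}{f_\pm},\qquad M=-\big(k-\tfrac12\big)\frac{b_t}b(A_++A_-)+(ch-c_y)(A_+-A_-).
\]
Then, with suprema taken over $y\le2t$,
\begin{align*}
\frac{\D}{\D t}\big(\cE-\ip{Mbf}{f_t}\big)\le{}&\sup\big(2k|b_y|-c\,\Theta_y+|\Theta_t|\big)\,\cE+O(1)\sup\big(|\nabla M|+k|Mb_t|\big)\|f\|\|\nabla f\|\\
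&+O(1)\big(\sup A_-\,\|\nabla f\|+\sup|M|\,\|f\|\big)\|\cR\| .
\end{align*}
\end{Lemma}

\begin{proof}
A direct computation gives
\[
\partial_tf_\pm^2\pm z^{-1}\partial_y(zcf_\pm^2)=-\big(k-\tfrac12\big)\frac{b_t}b(f_\pm^2+f_+f_-)\pm(ch-c_y)f_+f_-+2c\cR f_\pm .
\]
Multiply by $A_\pm$, add, and integrate against $z\D y$. The boundary fluxes cancel, and so do the terms $b_tf_\pm^2$. The mixed terms add up to $\ip{Mf_+}{f_-}$. Since $f_+f_-=bf_t^2-f_y^2$, testing the equation with $Mf$ gives
\[
\ip{Mf_+}{f_-}=\frac{\D}{\D t}\ip{Mbf}{f_t}+\ip{((k-1)Mb_t-M_tb)f}{f_t}+\ip{M_yf}{f_y}-\ip{Mf}{\cR}.\qedhere
\]
\end{proof}

\subsection{Passage through the layers}

\begin{Proposition}[{\bf Amplification}]\label{P2}
For admissible $\sigma$ and $t_{J+1}\le t'\le t\le T_0$,
\begin{align}
\|\alpha(t')\|&\ls\exp\Big(-\frac14\int_{t'}^t\lambda\Big)\|\alpha(t)\|,\label{grow}\\
\|\nabla\psi(t)\|^2&\le K^{60}\om^3\|\alpha(t)\|^2 .\label{rev}
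\end{align}
\end{Proposition}

\begin{proof}
By \eqref{quasi}, initially $\alpha=\sigma\tom_{J+1}^{3/2}(e_{J+1}+o(1))$ and $\|\nabla\psi\|^2\ls\om^3\|\alpha\|^2$. We show that \eqref{rev} implies \eqref{grow}, and that \eqref{grow} implies \eqref{rev} with $O(K^{57})$ in place of $K^{60}$. The proposition then follows by continuity. Both implications use
\begin{equation}\label{int}
\|\psi\|\asymp\|G\|\le\|\alpha\|^{2/3}\|BG\|^{1/3},\qquad\|BG\|\ls\|\psi_y\|+aP\om\|\psi\| .
\end{equation}
On $I_j$ we rescale to $\om_j=1$.

\medskip\noindent\emph{From \eqref{rev} to \eqref{grow}.}
We have $\|G\|\ls K^{10}\|\alpha\|$ and $\|BG\|\ls K^{30}\|\alpha\|$. Equation \eqref{pert} reads
\[
\alpha_t=-iB\alpha+iB^{1/2}(G-\psi),\qquad G=B^{1/2}{\rm Re}\,\alpha .
\]
By Proposition \ref{P1}(ii), Lemma \ref{L2} and \eqref{bb},
\[
G-\psi=\Big(-\frac{\gamma+1}\gamma a\chi_j\beta_j\cos\Omega_jt+\varkappa\Big)G,\qquad|\varkappa|\ls a^{21/20},\quad|\varkappa_y|\ls aP .
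\]
We use $\|B^{1/2}f\|^2\le\|f\|\|f_y\|$. The term with $\varkappa$ contributes $O(a^{41/40}K^{20})\|\alpha\|$. Inserting $\Pi$ on both sides of $\beta_j$ costs $O(aK^{-20})\|\alpha\|$. Since $\lambda\gtrsim aK^{-2}$,
\[
\alpha_t=-iB\alpha-i\,\frac{\gamma+1}{4\gamma}\,a\chi_j\,(e^{i\Omega_jt}+e^{-i\Omega_jt})V(\alpha+\overline\alpha)+O(\lambda/K)\|\alpha\| .
\]

The entries of the four terms oscillate with the frequencies $\varpi_k\pm\varpi_l\pm\Omega_j$. We remove the entries whose frequency has modulus at least $\delta_0$, by the substitution
\[
\widetilde\alpha=\alpha+a\chi_j\sum_\pm e^{\pm i\Omega_jt}(Y_\pm\alpha+Y'_\pm\overline\alpha).
\]
Up to a constant factor, the entries of $Y_\pm,Y'_\pm$ are those of $V$ divided by the corresponding frequency. By Lemma \ref{L3}, their norms are $O(K^{301})$. The new errors are thus $O(a^2K^{602})\|\alpha\|=O(\lambda/K)\|\alpha\|$. We obtain
\[
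\widetilde\alpha_t=-iB\widetilde\alpha-i\,\frac{\gamma+1}{4\gamma}\,a\chi_j\Big[\big(e^{-i\Omega_jt}V^-+e^{i\Omega_jt}(V^-)^*\big)\widetilde\alpha+e^{-i\Omega_jt}V^+\overline{\widetilde\alpha}\Big]+O(\lambda/K)\|\alpha\| .
\]
The operator in the inner parentheses is self--adjoint, so it does not change the norm.

Put $\xi_i=e^{\sqrt{-1}\,\tom_it}\ip{\widetilde\alpha}{e_i}$ for $i=j,j+1$. Let $\alpha^\perp$ be the component of $\widetilde\alpha$ orthogonal to $e_j$ and $e_{j+1}$. By \eqref{quasi}, these two vectors are orthogonal up to $O(K^{-2000})$. For $\xi_\pm=\xi_j\mp i\,{\rm sgn}(\Gamma_j)\overline{\xi_{j+1}}$, Lemmas \ref{L1} and \ref{L3} give
\begin{equation}\label{ode}
\xi_\pm'=\pm\lambda\chi_j\xi_\pm+O(\lambda/K)\|\alpha\|,\qquad\|\alpha^\perp\|'=O(\lambda/K)\|\alpha\| .
\end{equation}

Suppose that $|\xi_+|\ge\frac12\|\alpha\|$ at $t_{j+1}$, which is true for $j=J$. The ratio $\zeta=(|\xi_-|+\|\alpha^\perp\|)/|\xi_+|$ is initially at most $6$, and
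\[
\zeta'\le-\lambda\chi_j\zeta+O(\lambda/K)(1+\zeta)^2 .
\]
Recall that $\chi_j=1$ outside two intervals of length $1/\lambda$, and that $\lambda|I_j|$ is large. Hence $\zeta\le7$ on $I_j$ and $\zeta(t_j)=o(1)$.

At the end points $\widetilde\alpha=\alpha$. So $\alpha(t_j)$ lies, up to a relative error $o(1)$, in the span of $e_j$ and $e_{j+1}$, with components of equal modulus. Its component along $e_{j-1}$ is $o(1)\|\alpha\|$. The assumption on $\xi_+$ therefore holds at the start of $I_{j-1}$. Finally, $\|\alpha\|\asymp|\xi_+|$ and \eqref{ode} give \eqref{grow}. The constant lost on each $I_j$ is absorbed because $\lambda|I_j|$ is large.

\medskip\noindent\emph{From \eqref{grow} to \eqref{rev}.}
By \eqref{pert},
\begin{equation}\label{low}
b\psi_{tt}+2b_t\psi_t+L\psi=\cR,\qquad|\cR|\ls(|q_{tt}|+q_t^2)|\psi|+\psi_t^2 .
\end{equation}
Apply Lemma \ref{L4} on $I_j$ with $\Theta=\Theta(y)$ such that $0\le\Theta_y\le aK$, $\Theta_y=aK$ on $[K^{-4},K^4]$, and $\Theta_y=0$ outside $[K^{-4}/2,2K^4]$. Then $\Theta\ls aK^5$, and $w^{-1/2}\ls K^5$ on the support of $\Theta$. By \eqref{bb},
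\[
\sup(4|b_y|-c\,\Theta_y)\ls aK^{-3},\qquad|M|\ls aK^{10},\qquad|\nabla M|\ls aK^{15}.
\]
By \eqref{int}, $\|\psi\|\ls K^{-20}\|\nabla\psi\|+K^{10}\|\alpha\|$. In the original units, $\widetilde\cE=\cE-\ip{Mb\psi}{\psi_t}$ therefore satisfies
\[
\big|\widetilde\cE-2\|\nabla\psi\|^2\big|\le o(1)\big(\|\nabla\psi\|^2+\om^3\|\alpha\|^2\big),\qquad\widetilde\cE'\ls\frac\lambda K\|\nabla\psi\|^2+\lambda K^{57}\om^3\|\alpha\|^2 .
\]
The growth rate $\lambda/K$ is much smaller than the rate in \eqref{grow}. Gronwall's lemma thus gives $\|\nabla\psi\|^2\ls K^{57}\om^3\|\alpha\|^2$. The bounded factors lost at the times $t_j$ are absorbed as before.
\end{proof}

As $\lambda\ge t^{-3}$, Proposition \ref{P2} and \eqref{adm} imply
\begin{equation}\label{flat}
\|\psi(t)\|+\|\nabla\psi(t)\|\le C\ep\,e^{-1/t},\qquad\sigma\le C\ep\,e^{-1/t_{J+1}} .
\end{equation}

\section{Step 3 -- regularity}\label{S6}

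Estimate \eqref{flat} gives little information near the vacuum, where the weight $e^s$ is tiny. To recover \eqref{adm} we need derivatives of all orders.

\begin{Lemma}\label{L5}
For admissible $\sigma$ and every $n\ge2$, we have $\|\nabla\partial_t^n\psi(t)\|\le C_n\ep$, where $C_n$ is independent of $J$ and of $(P_j)$.
\end{Lemma}

\begin{proof}
The time derivatives of $\psi$ at $t_{J+1}$ are computed from \eqref{pert}. They are supported in $\cW_{J+1}$, where $|s|\le CJ\log J$. By \eqref{quasi}, \eqref{flat} and Proposition \ref{P1}(iii), they and their $y$--derivatives are bounded by $\ep$ times any power of $t_J$. We extend $\psi$ to earlier times by its Taylor polynomial of order $n+1$, cut off at $t_{J+2}$. The extension obeys the same bounds.

We first show that, for every $m$,
\begin{equation}\label{ret}
\|\psi\|_{L^2(t\le T_0,\,v\le v_0)}\le C_{n,m}\,\ep\,v_0^m .
\end{equation}
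For $t\le8v_0$ this follows from \eqref{flat}. For later times, consider the forward characteristic of $q+\psi$ through the point $t=8v_0$, $v=2v_0$. By \eqref{far} and \eqref{adm}, it stays in $v_0\le v\le4v_0$, and the region ahead of it lies in $t\le4y$. The coefficients of \eqref{low} are bounded there. The usual energy estimate on that region proves \eqref{ret}.

The function $f=\partial_t^n\psi$ satisfies the equation of Lemma \ref{L4} with $k=n+2$. Each term of $\cR$ is a bounded function times time derivatives of $q$ times at least one factor $\partial_t^i\psi$, $i\le n$. The total order is at most $n+2$. By Proposition \ref{P1}(iii), the factors involving $q$ are at most $C_nv^{-C_n}$. By the Gagliardo--Nirenberg inequality on half--lines in $t$, and the boundedness of $\psi,\psi_t,\psi_{tt}$, the remaining product is bounded in $L^2$ by $C_n\sum_{i\le n}\|\partial_t^i\psi\|_{L^2}$.

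Put $Y(t)^2=\int_0^t\|f_t\|^2$. On each dyadic region $v\asymp v_0$, interpolate $\partial_t^i\psi$ between \eqref{ret} and $Y$. The arbitrary power of $v_0$ absorbs $v^{-C_n}$. Summing over $v_0\ls t$, we get
\begin{equation}\label{Rn}
\int_0^t\big(\|f\|^2+\|\cR\|^2\big)\le C_{n,m}\,t^m(\ep+Y(t))^2\qquad\text{for every } m.
\end{equation}
The same bound holds for $\|f(t)\|^2\le2Y(t)(\int_0^t\|f\|^2)^{1/2}$.

Apply Lemma \ref{L4} with $\Theta=C_n\Psi(y/t^9)$, where $\Psi$ is non--decreasing, $\Psi=0$ on $[0,1]$, and $\Psi'(\xi)=1/\xi$ for $\xi\ge2$. Since $N=3J$, this function vanishes near $s_N$. By \eqref{bb}, we have $|b_y|\ls1/y$ everywhere and $|b_y|\ls1$ for $y\le2t^9$. The first supremum in Lemma \ref{L4} is thus at most $C_n/t$. The quantities $A_\pm$, $1/A_\pm$, $M$ and $\nabla M$ are at most $C_nt^{-C_n}$.

Gronwall's lemma therefore loses only a power of $t$, which \eqref{Rn} and the bounds at $t_{J+1}$ absorb. We obtain $\|\nabla f(t)\|^2\le C_n(\ep+Y(t))^2$. A second application of Gronwall's lemma finishes the proof.
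\end{proof}

\subsection{Choice of the atmosphere}

Combine Lemma \ref{L5}, \eqref{trace}, the boundedness of $\psi$, and the Landau--Kolmogorov inequality in $t$. This gives
\[
|\partial_t^k\psi|\le C_n^*\,e^{-ks/(2n)},\qquad k\le n,
\]
with $C_n^*$ independent of $(P_j)$. \emph{We now fix $(P_j)$ in \eqref{Pj} growing so slowly that $C^*_{\lceil P_j^2\rceil}\le j$ for all large $j$.} Constants may depend on this choice from now on.

On block $i$ we have $|s|\le2(i+1)P_i$. Taking $n=\lceil P_i^2\rceil$, we obtain
\begin{equation}\label{tail}
|\partial_t^k\psi|\le\min\{C_k\om_i^{1/2},\ C_{k,i}\,\ep\}\qquad\text{on block } i.
\end{equation}
The extensions used above vanish for $t\le0$. By Taylor's formula, \eqref{tail} thus holds with an arbitrary power of $t$ as an additional factor. By Proposition \ref{P1}(i), the same is true for $\partial_t^kG$, $k\le4$.

The Neumann condition gives
\begin{equation}\label{ps}
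\psi_s(t,s)=\int_{s_N}^se^{s'-s}w\,G_{tt}\D s' .
\end{equation}
Recall that $w\asymp\om_i^{-2}$ on block $i$, and note that $\sum_iP_i\om_i^{-3/2}<\infty$. Integrate \eqref{ps} from $s=0$, where $\psi=0$, and use dominated convergence over the blocks. For $k\le2$ and every $m$,
\[
\sup\,t^{-m}\big(|\partial_t^k\psi|+|\partial_t^k\psi_y|\big)\to0\qquad\text{as }\ep\to0,\ \text{uniformly in } J.
\]
The same then holds for $G_{tt}$. It also holds for $\psi_{yy}=G_{tt}-h\psi_y$, since $|h\psi_y|\ls\sup_s|G_{tt}|$ by \eqref{ps}. For small $\ep$, the first bound in \eqref{adm} therefore improves to $t/2$.

\subsection{Proof of Theorem \ref{T1}}\label{S62}

Fix a small $\ep$. The set of admissible $\sigma$ contains $0$. It is bounded by \eqref{flat} and closed by Lemma \ref{L5}. By the improvement just proved, every admissible $\sigma$ with $\|\alpha(T_0)\|<\ep$ is an interior point. Hence the largest admissible $\sigma$ satisfies $\|\alpha(T_0)\|=\ep$.

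Let $J\to\infty$ along a subsequence. By \eqref{tail} and \eqref{ps}, we obtain a smooth solution $\psi^\ep$ of \eqref{pert} on $(-\infty,T_0]\times(-\infty,0]$. It is supported in $y\le2t$, and all its derivatives are bounded by powers of $1/w$. By \eqref{trace}, \eqref{flat} and dominated convergence,
\[
C^{-1}\ep\le\|G(T_0)\|+\|G_t(T_0)\|\le C\ep .
\]
A rapidly decreasing sequence $\ep_k$ thus gives solutions that differ at $T_0$. They differ at every $t_1>0$ as well: on $[t_1,T_0]$ their first and second time derivatives are bounded, so the energy estimate for \eqref{low} gives forward uniqueness.

Set
\[
q^k=q+\psi^{\ep_k},\qquad u^k=u-\int_0^t(\psi^{\ep_k}+\psi^{\ep_k}_s)\D t' .
\]
These functions solve \eqref{lag}. Define the Eulerian fields by \eqref{eul}, with the edge $X^k(t)=x(t,-\infty)$ at the origin for $t=0$. Its acceleration $-q^k(t,-\infty)$ is bounded. The Eulerian state at a given time determines $q^k$ and $u^k$, and hence $q^k_t$. So the flows are distinct for each $t>0$.

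We have $\partial_x=(\gamma w)^{-1}q^{1/\gamma}\partial_s$, and the Eulerian time derivative is $\partial_t-u\partial_x$. By Proposition \ref{P1}(iv), every Eulerian derivative of $\vr,\vm,E,S,p$ and of the fluxes is bounded by a multiple of $(1+|s|)e^sw^{-n}$ for some $n$. By \eqref{wmu}, this tends to zero at the edge. The extensions by zero are therefore $C^\infty$.

The bounds on $u$, $\vt$ and $S$ follow from \eqref{eul}. For $t<0$ we have $q=1$ and $u=-t$ near the edge, and there $\vt_x=w'/w$ is bounded.

It remains to add the walls. Place one in the vacuum at $x=-1$. At $t=0$, continue the common state smoothly beyond $y=T_0/4$, with positive density and pressure, to a constant state at rest. Place the second wall inside that constant state. For some $T\ll T_0$, the non--degenerate local theory solves the equations to the right of the particle $y=T_0/6$ for $|t|\le2T$. By finite speed of propagation, this solution agrees with all our flows near that particle. Gluing gives the solutions $U^k$ on $[-2T,2T]$. \qed

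\section{Approximation without vacuum}\label{S7}

We prove Theorem \ref{T2} by filling the vacuum with a very light gas. Fix $k$ and $t_1\in(0,T)$, and drop the index $k$. It suffices to approximate $U$ on $[t_1,2T]$. We can then shift time by $t_1$ and let $t_1\to0$.

For $t_1/4\le t\le T_0$, all time derivatives of $q$ and $q_s/w$ are bounded near the edge. This follows from Proposition \ref{P1}(iii), \eqref{tail} and \eqref{ps}. Put $g=q(\cdot,-\infty)=-X''$ and $q^\flat=(1+X)^{-\gamma}$. Both are close to $1$.

For large $N$ put $\Lambda=\om_N$ and $s^\flat=s_N+P_{N-1}/2$. Keep $w$ for $s\ge s^\flat$. Replace the part $s<s^\flat$ by two layers:
\begin{itemize}
\item an interval of length $1/(\gamma\Lambda)$ on which $w=\Lambda$;
\item an interval of length $\Lambda^{-3}$ on which $w$ decreases smoothly to $w(s^\flat)$, with derivatives bounded by powers of $\Lambda$.
\end{itemize}
Solve \eqref{lag} in the direction of increasing $s$, starting from $q=q^\flat$, $u=0$, $x=-1$ at the left end.

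\medskip\noindent\emph{First layer.}
In the travel time variable this layer has length $1/(\gamma\sqrt\Lambda)$. The equation is $q_{yy}+\Lambda^{-1/2}q_y=F(q)_{tt}$, with data $q=q^\flat$, $q_y=-\Lambda^{-1/2}q^\flat$. Hence $q\to q^\flat$ with all time derivatives as $N\to\infty$. At the right end of the layer,
\[
x\to-1+(q^\flat)^{-1/\gamma}=X,\qquad u\to X',\qquad q+q_s=-u_t\to g .
\]

\medskip\noindent\emph{Second layer.}
Cut off $q-1$ and $q_s$ near the ends of the time interval. For $n\ge1$, inequality \eqref{side} involves only $q$, and it applies because $w'\le0$. Initially $\cE_n=O(\Lambda)$. A continuity argument gives $\fn=O(\Lambda^{1/2})$ and $\partial_t^nq_s=O(\Lambda^{1/2})$ across the layer. So $q$, $q+q_s$, $u$, $x$ and their time derivatives change by $O(\Lambda^{-2})$.

\medskip\noindent\emph{The original atmosphere.}
For $s\ge s^\flat$, as long as the time derivatives of $q$ remain bounded,
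\[
(q+q_s)_s=O(w),\qquad q_s=O(e^{s^\flat-s}+w),\qquad\fn^2=O(e^{2(s^\flat-s)}+w).
\]
By \eqref{side} and continuity, the solution exists with uniformly bounded time derivatives up to a point $s^*$ independent of $N$. We take $y(s^*)\ll t_1$.

At $s=s^\flat+N\to-\infty$, the pairs $(q,q_s)$ of the new and of the original solution both tend to $(g,0)$ with all time derivatives, for the times under consideration. Their difference $Z$ solves $Z_{ss}+Z_s=w(\widetilde bZ)_{tt}$. Here $\widetilde b$ is close to $1$ and has bounded time derivatives, and $\sup_t|\widetilde b_s|$ is integrable in $s$. The multiplier $\theta Z+Z_s$, together with finite speed of propagation, gives $Z\to0$ up to $s^*$ for $t_1/2\le t\le T_0-t_1$.

Beyond $s^*$ the problem is non--degenerate. At $s^*$, join the new Cauchy data $(q,u)$ to the original ones by a cut--off in $t_1/2\le t\le3t_1/4$. By continuous dependence, the new solution extends to $y\le T_0/4$, $t_1\le t\le2T$, and converges smoothly there. We attach the right part of the container as in Section \ref{S62}, using continuous dependence from time $t_1$.

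\medskip
The resulting solutions have positive density and temperature up to both walls. By \eqref{eul}, their specific entropy has a uniform lower bound. In the two added layers, each Eulerian derivative of the conserved quantities and fluxes is $O(|s^\flat|e^{s^\flat}\Lambda^n)$ for some $n$. This tends to zero because $|s^\flat|/N\to\infty$. Elsewhere the bound $(1+|s|)e^sw^{-n}$ holds uniformly. The sequence is thus bounded in $C^\infty$ and converges pointwise to $U$, so it converges in $C^\infty$. \qed

\section{Conclusion}

In the presence of vacuum, a smooth flow of an ideal gas can branch into infinitely many smooth flows. They contain no shocks and have the same total energy and total entropy. Neither shock admissibility conditions nor entropy production can distinguish them, and each is a limit of uniquely determined flows without vacuum. The measurable dependence on the data obtained in \cite{BFH,FL} therefore cannot be improved to continuity by any choice of selection, even for data converging in $C^\infty$.

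The construction needs both a vacuum boundary and a non--constant entropy. We do not know whether Corollary \ref{C1} holds with a smooth limit state that is free of vacuum. In that case, continuity could fail only after the classical solution has broken down.

\end{document}
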